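\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\Cy}{\mathcal C}

\title{Axisymmetric Solutions to the Navier-Stokes Equations Have No Blowups of Euler Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an axially symmetric suitable weak solution to the 3D Navier-Stokes equations is regular at any point where its scaled dissipation is dominated by the square root of its scaled kinetic energy. The two quantities may grow at {\it any} rate. The criterion covers Type I blowups as well as Type II blowups that follow the scaling of the Euler equations. We also rule out Seregin's scenario of axisymmetric Type II blowup for all power weights, and prove a sharp Liouville theorem for ancient axisymmetric Euler flows in the energy class.
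\end{abstract}

\section{Introduction}

The subject of this paper is Type II singularities of axially symmetric viscous flows. Such flows are regular as long as their scale-invariant energy quantities remain bounded \cite{S20}, and a double-logarithmic growth can be tolerated as well \cite{Pan,S22,CTZ}. We prove a regularity criterion that involves the same quantities but does not restrict their growth.

Put $r=(x_1^2+x_2^2)^{1/2}$ and
$$\Cy(R)=\{x\in\mathbb R^3:\,r<R,\ |x_3|<R\},\qquad Q(R)=\Cy(R)\times]-R^2,0[,$$
and abbreviate $\Cy=\Cy(1)$, $Q=Q(1)$. We work with the system
\begin{equation}\label{NSE}
\partial_tv+v\cdot\nabla v-\Delta v=-\nabla q,\qquad \dv v=0
\end{equation}
in the class of solutions introduced in \cite{CKN}, see also \cite{Lin}.

\begin{definition}
Functions $v$ and $q$ form a suitable weak solution in $Q$ if $v\in L_{2,\infty}(Q)$, $\nabla v\in L_2(Q)$, $q\in L_{3/2}(Q)$, system \eqref{NSE} holds in distributions, and
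\begin{multline*}
\int_{\Cy}\varphi|v|^2(x,t)\,dx+2\int_{-1}^t\!\int_{\Cy}\varphi|\nabla v|^2dx\,dt'\\
\le\int_{-1}^t\!\int_{\Cy}\Big(|v|^2(\partial_t\varphi+\Delta\varphi)+(|v|^2+2q)\,v\cdot\nabla\varphi\Big)dx\,dt'
\end{multline*}
for a.a. $t$ and all smooth $\varphi\ge0$ vanishing near the parabolic boundary of $Q$.
\end{definition}

Throughout, $v$ and $q$ denote a suitable weak solution in $Q$ that is axially symmetric: $q$ and the cylindrical components $v_r,v_\theta,v_3$ do not depend on $\theta$. The origin $z=(x,t)=0$ is a regular point if $v\in L_\infty(Q(R))$ for some $R>0$. The scale-invariant energy quantities are
$$A(R)=\esssup_{-R^2<t<0}\frac1R\int_{\Cy(R)}|v|^2dx,\qquad E(R)=\frac1R\int_{Q(R)}|\nabla v|^2dz,$$
$$C(R)=\frac1{R^2}\int_{Q(R)}|v|^3dz,\qquad D(R)=\frac1{R^2}\int_{Q(R)}|q|^{\frac32}dz,$$
and we set
$$F(R)=1+A(R)+C(R)+D(R).$$
Two known facts about axisymmetric suitable weak solutions will be used. The first is that
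\begin{equation}\label{swirl}
\sigma:=rv_\theta\in L_\infty(Q(1/2)),
\end{equation}
see \cite{SS,S20} or \cite[Lemma 2.1]{CTZ}. The second is the absence of Type I blowups \cite[Theorem 2.1]{S20}:
\begin{equation}\label{typeI}
\limsup_{R\to0}E(R)<\infty\quad\Longrightarrow\quad z=0\ \mbox{is a regular point.}
\end{equation}

Flows without swirl are regular \cite{L68,UY}. For earlier Type I results see \cite{CSTY,KNSS,SS}, and for criteria on a single component see \cite{Wei,Pal,Z26}. Type II blowups have been studied by Seregin in \cite{S23,S24,S25,S26} by means of the Euler scaling. Given a non-decreasing weight $f$ with $f(0+)=0$, his scenario consists of the bound
\begin{equation}\label{scenario}
\sup_{0<R<1}\big\{f^2(R)A(R)+f(R)E(R)+f^2(R)D(R)\big\}<\infty
\end{equation}
and the requirement that the zoomed fields
\begin{equation}\label{zoom}
Rf(R)\,v(Ry,R^2f(R)s)
\end{equation}
do not tend to zero as $R\to0$ in a certain mixed Lebesgue space, see \cite[Section 3]{S26}. A limit of these fields is a non-trivial ancient solution to the Euler equations. The Liouville theorems available for it need further assumptions, so the scenario has remained open even under axial symmetry. Recently, Constantin, Ignatova, and Vicol \cite{CIV2} proved regularity under the pointwise bounds $|v|\le c\ell(t)/|t|$ and $|\nabla^2v|\le c/(|t|\ell(t))$ with a length $\ell(t)\gg|t|^{1/2}$, or under similar bounds on the vorticity.

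A rough picture, not used in the proofs, explains our hypothesis. Think of a vortex of size $R$ and velocity $K/R$ that lives for $N\ge1$ turnover times $R^2/K$. Then $A\sim K^2$, $E\sim NK$, and $F\sim NK^2$. Type I means that the Reynolds number $K$ is bounded. We say that a blowup is of {\it Euler type} if $E^2/F\sim N$ is bounded, whatever $K$ is. A collapse with length $\ell(t)$ and velocity $\ell(t)/|t|$ is of this kind if $\ell=|t|^\gamma$ with $2/5\le\gamma<1/2$, in which case $K\sim R^{2-1/\gamma}$, or if $\ell$ is a logarithmic enlargement of $|t|^{1/2}$. Our main result is that blowups of Euler type do not exist.

\begin{theorem}\label{main}
Let $v$ and $q$ be an axially symmetric suitable weak solution in $Q$ such that
\begin{equation}\label{crit}
\limsup_{R\to0}\frac{E(R)}{\sqrt{F(R)}}<\infty.
\end{equation}
Then $z=0$ is a regular point of $v$. More generally, if $g\ge1$ is a non-increasing function on $]0,1]$ and $E/(g+\sqrt F)$ is bounded, then $E/g$ is bounded.
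\end{theorem}

In particular, the condition $E\le M(1+\sqrt A)$ is sufficient for regularity, for any constant $M$. The exponent $1/2$ in \eqref{crit} is the critical one: with a smaller power of $F$, the condition would reduce to Type I by general inequalities, see \eqref{FG}.

The next theorem deals with Seregin's scenario. Of the three bounds in \eqref{scenario}, it needs only the one on $E$.

\begin{theorem}\label{scen}
Let $v$ and $q$ be an axially symmetric suitable weak solution in $Q$. Let $f>0$ be non-decreasing on $]0,1]$ with $f(0+)=0$, and assume that $fE$ is bounded.

{\rm(i)} For each $\delta>0$, the integers $j\geq 0$ with $f^2(2^{-j})F(2^{-j})\ge\delta$ form a set of density zero.

{\rm(ii)} If, in addition,
\begin{equation}\label{fcond}
\sup_{n\ge1}\ \frac1n\liminf_{R\to0}\frac{f(2^nR)}{f(R)}=\infty,
\end{equation}
then $f^2(R)F(R)\to0$ as $R\to0$.
\end{theorem}

Condition \eqref{fcond} holds for the weights $f=R^{\alpha-1}\ln^{-\gamma}(e/R)$ with $\alpha>1$, which are the power weights of \cite{S23,S24,S25,S26}. By (ii), the fields \eqref{zoom} then tend to zero in $L_{2,\infty}(Q)$. By interpolation, they tend to zero in every mixed space whose exponents lie strictly below a pair of energy exponents, so the scenario is impossible. Part (i) applies to {\it every} singular point, since by \eqref{typeI} one can take $1/f(R)=1+\sup_{R\le a\le1}E(a)$.

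The same method gives a Liouville theorem for the limit problem, with swirl allowed. By a weak solution to the Euler equations we mean a divergence free field $u$ such that $u$ and $\nabla u$ are locally square integrable and
\begin{equation}\label{euler}
\int(u\cdot\partial_t\phi+u\otimes u:\nabla\phi)\,dz=0
\end{equation}
for all smooth compactly supported divergence free fields $\phi$.

\begin{theorem}\label{liou}
Let $u$ be an axially symmetric weak solution to the Euler equations in $\mathbb R^3\times]-\infty,0[$. Assume that, for some $\kappa>0$ and $M>0$,
\begin{equation}\label{liouhyp}
\int_{Q(a)}|u|^2dz\le Ma^3,\qquad\int_{Q(a)}|\nabla u|^2dz\le Ma^{1-\kappa}\qquad\mbox{for all }a\ge1.
\end{equation}
Then $\nabla u=0$.
\end{theorem}

The theorem fails for $\kappa=0$. Indeed, Hill's vortex $u=U(x-te_3)$ has $U\in W^1_2(\mathbb R^3)$, and both integrals are $O(a)$ for it. Applied to $u(x,t-1)$, Theorem \ref{liou} excludes axisymmetric Euler solutions
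$$u=|t|^{\gamma-1}U(x/|t|^\gamma,\ln|t|),\qquad 0<\gamma<1/2,$$
where $U\neq0$ is periodic in its last argument, belongs to $L_6(\mathbb R^3)$ in the first one, and has a finite Dirichlet integral over a period. For exactly self-similar profiles with pointwise regularity, such a result is due to \cite{CIV1,CIV2}.

Theorems \ref{main} and \ref{scen} follow from one estimate, valid for all axisymmetric solutions. Write $E_j=E(2^{-j})$ and $F_j=F(2^{-j})$, and define
$$G_j=\max_{0\le i\le j}2^{-\frac{j-i}8}(1+E_i),\qquad\mathcal S_\varepsilon=\{j:\,F_j\ge\varepsilon G_j^2\}.$$
Even without symmetry, $F_j\le cG_j^2$ for large $j$. The estimate says that this bound is rarely attained.

\begin{pro}\label{key}
For each $\varepsilon>0$ there is a number $N(\varepsilon)$ with the following property. Given $n\ge1$, there exists $K_*=K_*(n,\varepsilon,v,q)$ such that
\begin{equation}\label{keyest}
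\sum_{\substack{1\le j\le n\\ i+j\in\mathcal S_\varepsilon}}\frac{G_{i+j}}{j}\le N(\varepsilon)\,G_i\qquad\mbox{whenever }G_i\ge K_*.
\end{equation}
\end{pro}

The proof rests on two observations. At each scale in $\mathcal S_\varepsilon$, the quantity $\omega_\theta/r$ exceeds a definite level on a set of definite volume. In the Euler limit this set is transported, so it must have come from far away, and bringing it across $j$ dyadic scales costs dissipation of order $G_{i+j}/j$. The costs of different levels add up, and the harmonic series diverges.

Several ingredients are borrowed. The Euler zoom and the vanishing of the swirl in the limit are taken from \cite{S23,S24}. Transport of $\omega_\theta/r$ in the limit is exploited in \cite{S24,S26} and, along backward characteristics, in \cite{CIV1,CIV2}. We use the DiPerna--Lions commutator lemma \cite{DL}, and the factor $1/j$ comes from the Leray inequality that is applied for another purpose in \cite{S22}. The new point is the cost estimate, Lemma \ref{cost}, which needs only the energy class, and its summation over scales.

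We do not settle the regularity problem for axisymmetric flows. Blowups with unbounded $E^2/F$ remain possible. For slowly varying weights such as $f=\ln^{-\gamma}(e/R)$, Theorem \ref{scen} confines Seregin's scenario to a set of scales of density zero but does not exclude it. Theorem \ref{main} neither contains nor follows from the criteria of \cite{S22} and \cite{CIV2}.

Absolute constants are denoted by $c$, $c_0$, $c_1$, and a subscript such as in $c_\varepsilon$ indicates dependence on a parameter. We write $\|\cdot\|_{p,\omega}$ for the norm in $L_p(\omega)$, omitting $\omega$ when $\omega=\Cy$. A comma in a lower index denotes a partial derivative.

\section{Proof of Proposition \ref{key}}

{\bf Step 1.} {\it Energy estimates and the Euler scaling.} Let $[v]_R$ be the mean value of $v(\cdot,t)$ over $\Cy(R)$, and let
$$\widetilde C(R)=\frac1{R^2}\int_{Q(R)}|v-[v]_R|^3dz.$$
For $0<R\le1$ and $0<\tau\le1/4$,
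\begin{equation}\label{iter}
F(\tau R)\le c+c\tau F(R)+c\tau^{-2}\widetilde C(R),\qquad\widetilde C(R)\le cA^{\frac12}(R)E(R).
\end{equation}
These estimates are standard, cf. \cite{GKT}, and we only recall where they come from. The local energy inequality gives $A(\tau R)\le c(1+C(2\tau R)+D(2\tau R))$. Next, put $w=v-[v]_R$. In $\Cy(R)$, the pressure is the sum of a harmonic function and a Calder\'on--Zygmund transform of $w\otimes w$. Splitting $v$ and $q$ in this way, we get
$$C(2\tau R)+D(2\tau R)\le c\tau(C(R)+D(R))+c\tau^{-2}\widetilde C(R),$$
and the first estimate follows. The second one follows from the inequalities
$$\|w\|^3_{3,\Cy(R)}\le\|w\|_{2,\Cy(R)}\|w\|^2_{4,\Cy(R)}\le cR^{\frac12}\|v\|_{2,\Cy(R)}\|\nabla v\|^2_{2,\Cy(R)}.$$

Since $E_{j+1}\le2E_j$ and $G_{j+1}=\max\{2^{-1/8}G_j,\,1+E_{j+1}\}$, we have
\begin{equation}\label{Greg}
G_j\ge1,\qquad2^{-\frac18}G_j\le G_{j+1}\le2G_j.
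\end{equation}
In particular, $G_j$ can be large only if $j$ is large. Take $\tau=2^{-m}$ in \eqref{iter} with a large absolute constant $m$. Young's inequality gives $F_{j+m}\le2^{-m/2}F_j+cG_j^2$, and hence
$$F_{j+m}/G^2_{j+m}\le2^{-m/4}F_j/G_j^2+c.$$
Therefore there is an index $j_0=j_0(v,q)$ such that
\begin{equation}\label{FG}
F_j\le c_0G_j^2\qquad\mbox{for }j\ge j_0.
\end{equation}

With $R=2^{-j}$, we introduce the scaled functions
$$v^j(y,s)=\frac R{G_j}\,v\Big(Ry,\frac{R^2s}{G_j}\Big),\qquad q^j(y,s)=\frac{R^2}{G_j^2}\,q\Big(Ry,\frac{R^2s}{G_j}\Big).$$
They solve the Navier-Stokes equations with viscosity $1/G_j$. Let $\Lambda=2^k$ with $0\le k\le j-j_0$, and let $T=]-\Lambda^2G_j,0[$. Since $G_{j-k}\le\Lambda^{1/8}G_j$, a change of variables and \eqref{FG} give
\begin{equation}\label{bounds}
\begin{gathered}
\esssup_{s\in T}\int_{\Cy(\Lambda)}|v^j|^2dy\le c_0\Lambda^{\frac54},\qquad\int_T\int_{\Cy(\Lambda)}|\nabla v^j|^2dy\,ds\le\Lambda^{\frac98},\\
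\int_T\int_{\Cy(\Lambda)}\big(|v^j|^3+|q^j|^{\frac32}\big)dy\,ds\le c_0\Lambda^{\frac94}.
\end{gathered}
\end{equation}
By \eqref{swirl}, for $j\ge1$,
\begin{equation}\label{noswirl}
r|v^j_\theta|\le\|\sigma\|_{\infty,Q(1/2)}/G_j\qquad\mbox{in }\Cy\times]-G_j,0[.
\end{equation}

\medskip\noindent
{\bf Step 2.} {\it The cost of transporting level sets.} In this step, $u$ is an axially symmetric weak solution to the Euler equations in $Q$ with
$$\mathcal H:=\|u\|^2_{2,Q}<\infty,\qquad\mathcal E:=\|\nabla u\|^2_{2,Q}<\infty.$$
We put $\omega_\theta=u_{r,3}-u_{3,r}$ and $\Gamma=\omega_\theta/r$. Note that $|u_r|/r\le|\nabla u|$ and $|\omega_\theta|\le c|\nabla u|$.

\begin{lemma}\label{flux}
Let either $\Theta=ru_\theta$, or $u_\theta=0$ and $\Theta=\Gamma$. For $\lambda>0$, set
$$S_\lambda(t)=\{x\in\Cy:\,|\Theta(x,t)|>\lambda\},\qquad V(\lambda)=\esssup_{-1<t<0}|S_\lambda(t)\cap\Cy(1/2)|.$$
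Then
$$V(\lambda)\le c\int_{-1}^0\int_{S_\lambda(t)}(1+|u|)\,dx\,dt.$$
\end{lemma}

\begin{proof}
Let $\psi\in C_0^\infty(Q\setminus\{r=0\})$ be axially symmetric. In \eqref{euler}, take $\phi=r\psi e_\theta$ in the first case and $\phi=\curl(\psi e_\theta/r)$ in the second one. In both cases we obtain
$$\int\Theta(\partial_t\psi+u\cdot\nabla\psi)\,dz=0.$$
Averaging over rotations removes the symmetry assumption on $\psi$. Thus $\partial_t\Theta+\dv(\Theta u)=0$ away from the axis, where both $\Theta$ and $\nabla u$ are locally square integrable.

Let the subscript $\varrho$ denote mollification in $x$. By \cite[Lemma II.1]{DL}, for a.a. $t$ the commutator $u\cdot\nabla\Theta_\varrho-\dv(\Theta u)_\varrho$ tends to zero locally in $L_1$, and its local $L_1$-norms are bounded by a constant times the product of local $L_2$-norms of $\nabla u$ and $\Theta$. By dominated convergence in $t$, the function $\partial_t\Theta_\varrho+u\cdot\nabla\Theta_\varrho$ tends to zero locally in $L_1(Q\setminus\{r=0\})$. Consequently,
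\begin{equation}\label{renorm}
\partial_tb(\Theta)+\dv(b(\Theta)u)=0
\end{equation}
away from the axis, for any $b\in C^1(\mathbb R)$ with bounded $b$ and $b'$. By bounded pointwise approximation, \eqref{renorm} remains true when $b$ is the indicator of $\{|s|>\lambda\}$.

If a test function is cut off at distance $\varrho$ from the axis, the additional term in the weak form of \eqref{renorm} is at most a constant times
$$\int_{Q\cap\{r<\varrho\}}\frac{|u_r|}r\,dz\le\int_{Q\cap\{r<\varrho\}}|\nabla u|\,dz\to0.$$
So \eqref{renorm} holds in all of $Q$.

Now let $\varphi\in C_0^\infty(\Cy)$ satisfy $0\le\varphi\le1$ and $\varphi=1$ in $\Cy(1/2)$. The function $m(t)=\int_{S_\lambda(t)}\varphi\,dx$ has a weak derivative with $|m'(t)|\le c\int_{S_\lambda(t)}|u|\,dx$. It remains to note that $V(\lambda)\le\esssup m\le\int_{-1}^0(m+|m'|)\,dt$.
\end{proof}

We shall need the Leray inequality
\begin{equation}\label{leray}
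\int_\Cy\frac{|h|^2}{r^2\ln^2(e/r)}\,dx\le c\big(\|h\|_2^2+\|\nabla h\|^2_2\big),\qquad h\in W^1_2(\Cy).
\end{equation}
It follows, after a cut-off in $r$, from the classical planar inequality applied in each cross-section, cf. \cite[Lemma 2.2]{S22}.

Call a finite set $\mathcal L\subset[2,\infty[$ lacunary if any two of its elements differ by a factor of at least $2$, and put
$$\|\mathcal L\|=\Big(\sum_{\lambda\in\mathcal L}\frac1{\ln^2\lambda}\Big)^{\frac12}.$$
The $k$-th smallest element of $\mathcal L$ is at least $2^k$, so $\|\mathcal L\|\le c$.

\begin{lemma}\label{cost}
Let $u_\theta=0$ and $\Theta=\Gamma$. For any lacunary set $\mathcal L$,
$$\sum_{\lambda\in\mathcal L}\frac{\lambda V(\lambda)}{\ln\lambda}\le c\,\mathcal E+c\,(1+\mathcal H^{\frac12})\,\mathcal E^{\frac12}\,\|\mathcal L\|.$$
\end{lemma}

\begin{proof}
Fix a time $t$ and write $u=[u]+w$, where $[u]$ is the mean value over $\Cy$. Then $\|w\|_2\le c\|\nabla u\|_2$. By lacunarity, the indicators $\chi_\lambda$ of the sets $S_\lambda$ satisfy
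\begin{equation}\label{lac}
\sum_{\lambda\in\mathcal L}\lambda\chi_\lambda\le2|\Gamma|,\qquad\sum_{\lambda\in\mathcal L}\lambda^2\chi_\lambda\le2|\Gamma|^2.
\end{equation}

For any measurable $S\subset\Cy$, at least half of $S$ lies outside the tube $\{2\pi r^2<|S|/2\}$, so $8\pi\int_Sr^2dx\ge|S|^2$. Hence
$$\sum_{\lambda\in\mathcal L}\lambda^2|S_\lambda|^2\le c\int_\Cy r^2\Gamma^2dx\le c\|\nabla u\|_2^2,$$
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{part1}
\sum_{\lambda\in\mathcal L}\frac\lambda{\ln\lambda}\int_{S_\lambda}(1+|[u]|)\,dx\le c\,(1+\|u\|_2)\|\nabla u\|_2\|\mathcal L\|.
\end{equation}

To handle $w$, split $S_\lambda$ at $r=\lambda^{-2}$. The inner part has volume at most $c\lambda^{-4}$, so
\begin{equation}\label{part2}
\sum_{\lambda\in\mathcal L}\frac\lambda{\ln\lambda}\int_{S_\lambda\cap\{r\le\lambda^{-2}\}}|w|\,dx\le c\sum_{\lambda\in\mathcal L}\frac{\|w\|_2}{\lambda\ln\lambda}\le c\|\nabla u\|_2\|\mathcal L\|.
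\end{equation}
In the outer part, $\ln(e/r)\le c\ln\lambda$. By \eqref{lac} and \eqref{leray},
\begin{equation}\label{part3}
\sum_{\lambda\in\mathcal L}\frac\lambda{\ln\lambda}\int_{S_\lambda\cap\{r>\lambda^{-2}\}}|w|\,dx\le c\int_\Cy\frac{|\omega_\theta|\,|w|}{r\ln(e/r)}\,dx\le c\|\nabla u\|_2^2.
\end{equation}
We add \eqref{part1}--\eqref{part3}, integrate in $t$, and apply Lemma \ref{flux}.
\end{proof}

\medskip\noindent
{\bf Step 3.} {\it Concentration of energy forces concentration of vorticity.} After a modification on a null set of times, $v$ is weakly continuous with values in $L_2(\Cy)$. We use this representative.

\begin{lemma}\label{conc}
For each $\varepsilon>0$ there are a power of two $\Lambda$ and a number $\delta\in]0,1[$, both depending only on $\varepsilon$, with the following property. If $j\in\mathcal S_\varepsilon$ and $G_j$ is large enough, then there exist an interval $I\subset]-\Lambda^2G_j,0[$ of length $\delta$ and a field $\phi\in C_0^\infty(\Cy(\Lambda))$ with $\|\phi\|_{C^3}\le1$ such that
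$$\int v^j(y,s)\cdot\curl\phi(y)\,dy\ge\delta\qquad\mbox{for all }s\in I.$$
\end{lemma}

\begin{proof}
Let $\mu\ge4$ be a power of two and $w=v^j-[v^j]_\mu$. Apply \eqref{iter} with $R=\mu2^{-j}$ and $\tau=1/\mu$, and divide by $G_j^2$. By \eqref{Greg} and \eqref{FG},
$$\varepsilon\le\frac c{G_j^2}+c\mu^{-\frac34}+c\int_{-\mu^2G_j}^0\int_{\Cy(\mu)}|w|^3dy\,ds.$$
Fix $\mu=\mu(\varepsilon)$ so large that the second term is at most $\varepsilon/4$. For large $G_j$, the integral is then at least $\varepsilon/c$.

Comparing it with the bound on $\nabla v^j$ in \eqref{bounds}, we find a time $s_0\in]-\mu^2G_j,0[$ at which $X=\|\nabla v^j\|_{2,\Cy(\mu)}$ is finite and
$$X^2<c_\varepsilon\|w\|^3_{3,\Cy(\mu)}.$$
Let $Y=\|w\|_{2,\Cy(\mu)}$ at that time. The Poincar\'e--Sobolev inequality gives $\|w\|^3_{3,\Cy(\mu)}\le c_\varepsilon X^{3/2}Y^{3/2}$ and $Y\le c_\varepsilon X$. Thus $0<Y\le c_\varepsilon X\le c_\varepsilon Y^3$. Also $Y\le\|v^j\|_{2,\Cy(\mu)}\le c_\varepsilon$ by \eqref{bounds}. It follows that, for some $B=B(\varepsilon)$, the field $U=v^j(\cdot,s_0)$ satisfies
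\begin{equation}\label{class}
\begin{gathered}
\dv U=0,\qquad\|U\|_{2,\Cy(\mu)}\ge1/B,\qquad\|\nabla U\|_{2,\Cy(\mu)}\le B,\\
\|U\|^2_{2,\Cy(\Lambda)}\le c_0\Lambda^{\frac54}.
\end{gathered}
\end{equation}
Here $\Lambda\ge2\mu$ is any fixed power of two, and $j$ is large.

A field that is harmonic in $\Cy(\Lambda)$ and obeys the last bound in \eqref{class} is at most $c\Lambda^{-7/8}$ in $\Cy(\mu)$. We fix $\Lambda=\Lambda(\varepsilon)$ so large that no harmonic field satisfies \eqref{class}.

We claim that there is $\delta_1=\delta_1(\varepsilon)>0$ such that every $U$ satisfying \eqref{class} admits $\phi$ as in the statement with $\int U\cdot\curl\phi\,dy\ge2\delta_1$. Otherwise, some sequence of fields satisfying \eqref{class} would converge, weakly in $L_2(\Cy(\Lambda))$ and strongly in $L_2(\Cy(\mu))$, to a curl free field satisfying \eqref{class}. That field would be harmonic, a contradiction.

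Finally, by the equation and \eqref{bounds},
$$\Big|\frac d{ds}\int v^j\cdot\curl\phi\,dy\Big|=\Big|\int\Big(v^j\otimes v^j:\nabla\curl\phi+\frac1{G_j}v^j\cdot\Delta\curl\phi\Big)dy\Big|\le c_\varepsilon.$$
So the lemma holds with $I=]s_0-\delta,s_0[$ and a sufficiently small $\delta\le\delta_1$.
\end{proof}

\medskip\noindent
{\bf Step 4.} {\it Conclusion.} With $\Lambda$ and $\delta$ from Lemma \ref{conc}, set
$$\beta=\min\Big\{\frac\delta{2\Lambda|\Cy(\Lambda)|},\ \frac{\delta^3}{8\Lambda^{9/8}}\Big\},$$
and choose $j_1=j_1(\varepsilon)\ge1$ so that $2^{-j_1}\Lambda\le1/2$ and $4^{j_1}\beta\ge2$. By \eqref{Greg}, the terms with $j<j_1$ contribute at most $2^{j_1}G_i$ to the sum in \eqref{keyest}.

Fix $n$ and consider any sequence of indices $i$ along which $G_i\to\infty$. Passing to a subsequence, we may assume that the set
$$\mathcal J=\{j:\,j_1\le j\le n,\ i+j\in\mathcal S_\varepsilon\}$$
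does not depend on $i$, and that $G_{i+j}/G_i\to\gamma_j\in[2^{-j/8},2^j]$ for $1\le j\le n$. It suffices to prove that
\begin{equation}\label{goal}
\sum_{j\in\mathcal J}\frac{\gamma_j}j\le\frac{c_1}{\beta^2}.
\end{equation}
Indeed, the proposition then follows by contradiction, with $N=2^{j_1}+c_1\beta^{-2}+1$.

The scaled fields are related by
\begin{equation}\label{rel}
v^{i+j}(y,s)=\frac{2^{-j}G_i}{G_{i+j}}\,v^i\Big(2^{-j}y,\frac{4^{-j}G_i}{G_{i+j}}\,s\Big).
\end{equation}
For $j\in\mathcal J$ and large $i$, Lemma \ref{conc} provides an interval $I$ for $v^{i+j}$. In the time variable of $v^i$, it becomes an interval of length at most $1/2$ inside $]-G_i/4,0[$. It is therefore contained in one of the windows
$$W_m=]-1-m/2,\,-m/2[\ \subset\ ]-G_i,0[,\qquad m\in\{0,1,2,\dots\}.$$
Choose such a window for each $j$, and group together those $j$ that share a window. Along a further subsequence, the resulting partition of $\mathcal J$ into classes $\mathcal J_\alpha$ does not depend on $i$.

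For each $\alpha$, restrict $v^i$ to $\Cy$ and to the window of $\mathcal J_\alpha$, and shift the time so that the window becomes $]-1,0[$. By \eqref{bounds} with $\Lambda=1$, these fields are bounded in $L_2(-1,0;W_2^1(\Cy))$, and their time derivatives are bounded in $L_{3/2}(-1,0;W^{-1}_{3/2}(\Cy))$. By the Aubin--Lions lemma, a subsequence converges strongly in $L_2(Q)$ to a field $u^\alpha$.

Since the viscosity $1/G_i$ tends to zero, $u^\alpha$ is an axially symmetric weak solution to the Euler equations in $Q$. By \eqref{noswirl}, it has no swirl. We mark the quantities of Step 2 for $u^\alpha$ with the index $\alpha$. Each time belongs to at most two windows, so
\begin{equation}\label{budget}
\mathcal H_\alpha\le c_0,\qquad\sum_\alpha\mathcal E_\alpha\le2.
\end{equation}

Let $j\in\mathcal J_\alpha$, and shift the time in $v^{i+j}$ so that $I$ becomes $]0,\delta[$. By \eqref{rel}, along a subsequence these fields converge in $L_2(\Cy(\Lambda)\times]0,\delta[)$ to
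$$U(y,s)=\frac{2^{-j}}{\gamma_j}\,u^\alpha\Big(2^{-j}y,\ s_j+\frac{4^{-j}}{\gamma_j}s\Big)$$
with some $s_j\in[-1,0]$. Their gradients converge weakly in $L_2$, and the test fields $\phi$ may be assumed to converge uniformly. Lemma \ref{conc} and \eqref{bounds} yield
$$\int_0^\delta\!\int_{\Cy(\Lambda)}|\curl U|\,dy\,ds\ge\delta^2,\qquad\int_0^\delta\!\int_{\Cy(\Lambda)}|\curl U|^2dy\,ds\le2\Lambda^{\frac98}.$$
The set on which $|\curl U|>\delta/(2|\Cy(\Lambda)|)$ carries at least $\delta^2/2$ of the first integral. By the Cauchy--Schwarz inequality, its measure is at least $\delta^4/(8\Lambda^{9/8})\ge\beta\delta$. On this set, $|\curl U|/r>\beta$.

Now we return to $u^\alpha$, recalling that it has no swirl and that $2^{-j}\Lambda\le1/2$. We find
$$V_\alpha(\lambda_j)\ge\beta8^{-j},\qquad\mbox{where }\lambda_j=\beta\gamma_j8^j.$$
By \eqref{Greg} and the choice of $j_1$, the set $\mathcal L=\{\lambda_j:\,j\in\mathcal J\}$ is lacunary, its elements increase with $j$, and $\ln\lambda_j\le j\ln16\le3j$. Apply Lemma \ref{cost} to $u^\alpha$ and $\mathcal L_\alpha=\{\lambda_j:\,j\in\mathcal J_\alpha\}$, and sum over $\alpha$. By \eqref{budget},
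$$\frac{\beta^2}3\sum_{j\in\mathcal J}\frac{\gamma_j}j\le c\sum_\alpha\big(\mathcal E_\alpha+\mathcal E_\alpha^{\frac12}\|\mathcal L_\alpha\|\big)\le c+c\Big(\sum_\alpha\|\mathcal L_\alpha\|^2\Big)^{\frac12}=c+c\|\mathcal L\|\le c.$$
This is \eqref{goal}, and Proposition \ref{key} is proved.

\section{Proof of Theorem \ref{main}}

By \eqref{typeI}, the first statement follows from the second one with $g=1$. Put $g_j=g(2^{-j})$, which is a non-decreasing sequence, and let $M\ge1$ be such that
\begin{equation}\label{hyp}
E_j\le M\big(g_j+F_j^{\frac12}\big)\qquad\mbox{for all }j.
\end{equation}
It is enough to show that $G_j/g_j$ is bounded, because $E(R)\le2G_j$ and $g(R)\ge g_j$ for $2^{-j-1}\le R\le2^{-j}$.

Suppose that $G_j/g_j$ is unbounded. We choose parameters in the following order:
\begin{itemize}
\item $\varepsilon=(2M)^{-2}$ and $N_1=(1+N(\varepsilon))/(1-2^{-1/8})$;
\item $n\ge1$ and $\rho\in]0,1[$ with $\sum_{j=1}^n\rho^j/j\ge2N_1$, which is possible since the harmonic series diverges;
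\item an integer $T>n$ with $\rho^{T-n}<1-\rho$.
\end{itemize}
Replacing an index $j$ by the index $l\le j$ at which $\max_{i\le j}G_i$ is attained does not decrease $G_j/g_j$. So there are indices $l$ with $G_l=\max_{i\le l}G_i$ and $G_l/g_l$ as large as we please. By \eqref{Greg}, we can choose such an $l>T$ for which
\begin{equation}\label{range}
G_i\ge\max\{K_*,\,4Mg_i\}\qquad\mbox{for }l-T\le i\le l,
\end{equation}
where $K_*=K_*(n,\varepsilon,v,q)$ comes from Proposition \ref{key}.

Call an index $p$ a peak if $G_p=1+E_p$. If $p\in[l-T,l]$ is a peak, then \eqref{hyp} and \eqref{range} give
$$G_p\le2Mg_p+MF_p^{\frac12}\le\tfrac12G_p+MF_p^{\frac12},$$
so $p\in\mathcal S_\varepsilon$. At every index that is not a peak, the sequence $G$ drops by the factor $2^{-1/8}$.

Let $l-T\le i<l$ and $m=\min\{n,l-i\}$. We group the indices $i+1,\dots,i+m$ according to the last peak not exceeding them and sum the geometric series. By Proposition \ref{key},
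\begin{equation}\label{allscales}
\sum_{j=1}^m\frac{G_{i+j}}j\le\frac1{1-2^{-1/8}}\Big(G_i+\sum_{\substack{i<p\le i+m\\ p\text{ is a peak}}}\frac{G_p}{p-i}\Big)\le N_1G_i.
\end{equation}

In terms of $y_k=G_{l-k}$, we have $0<y_k\le y_0$, and \eqref{allscales} reads
$$\sum_{j=1}^{\min\{n,k\}}\frac{y_{k-j}}j\le N_1y_k,\qquad1\le k\le T.$$
Multiplying by $\rho^k$ and summing over $k$, we get
$$2N_1\sum_{k=0}^{T-n}\rho^ky_k\le\sum_{j=1}^n\frac{\rho^j}j\sum_{k=0}^{T-j}\rho^ky_k\le N_1\sum_{k=0}^T\rho^ky_k.$$
Therefore
$$y_0\le\sum_{k=0}^{T-n}\rho^ky_k\le\sum_{k=T-n+1}^T\rho^ky_k\le\frac{\rho^{T-n}}{1-\rho}\,y_0<y_0.$$
This contradiction proves Theorem \ref{main}.

\section{Proof of Theorem \ref{scen}}

Put $f_j=f(2^{-j})$. Since $f$ is monotone and $fE$ is bounded, there is a number $M$ such that $G_j\le M/f_j$ for all $j$. Fix $\delta>0$ and let
$$\mathcal T=\{j\ge j_0:\,f_j^2F_j\ge\delta\}.$$
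Then $\mathcal T\subset\mathcal S_\varepsilon$ with $\varepsilon=\delta/M^2$. By \eqref{FG},
\begin{equation}\label{lower}
G_j\ge(\delta/c_0)^{\frac12}/f_j\qquad\mbox{for }j\in\mathcal T.
\end{equation}

Fix $n$. If $\mathcal T$ meets $\{i+1,\dots,i+n\}$, then \eqref{Greg} and \eqref{lower} give $G_i\ge2^{-n}(\delta/c_0)^{1/2}/f_i$, which exceeds $K_*$ for large $i$. Proposition \ref{key} now shows that
\begin{equation}\label{fsum}
\sum_{\substack{1\le j\le n\\ i+j\in\mathcal T}}\frac{f_i}{j\,f_{i+j}}\le N_2:=N(\varepsilon)M(c_0/\delta)^{\frac12}
\end{equation}
for all sufficiently large $i$. The number $N_2$ does not depend on $n$.

To prove (i), use $f_i\ge f_{i+j}$ and average \eqref{fsum} over $i$. The upper density of $\mathcal T$ turns out to be at most $N_2/(1+\frac12+\dots+\frac1n)$. Since $n$ is arbitrary, the density is zero.

To prove (ii), suppose that $\mathcal T$ is infinite. Keeping only the term $j=n$ in \eqref{fsum}, we obtain
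$$\liminf_{R\to0}\frac{f(2^nR)}{f(R)}\le nN_2$$
for every $n$, which contradicts \eqref{fcond}. So $\mathcal T$ is finite for every $\delta$, that is, $f_j^2F_j\to0$. Finally, $f^2(R)F(R)\le4f_j^2F_j$ for $2^{-j-1}\le R\le2^{-j}$. Theorem \ref{scen} is proved.

\section{Proof of Theorem \ref{liou}}

We may assume that $\kappa\le1$. For $a\ge2$, the field $u^a(x,t)=au(ax,a^2t)$ is an axially symmetric weak solution to the Euler equations in $Q$. In the notation of Section 2, conditions \eqref{liouhyp} say that, for $u^a$,
\begin{equation}\label{small}
\mathcal H\le M,\qquad\mathcal E\le Ma^{-\kappa}.
\end{equation}

\medskip\noindent
{\bf Step 1.} {\it A weighted embedding.} For any axially symmetric function $h\in W_2^1(\Cy)$ and any $2\le p<\infty$,
\begin{equation}\label{emb}
\|r^{\frac12}h\|_p\le c_p\big(\|h\|_2+\|\nabla h\|_2\big).
\end{equation}
To see this, regard $\widetilde h=r^{1/2+1/p}h$ as a function on the rectangle $0<r<1$, $|x_3|<1$. By \eqref{leray},
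$$\iint\big(|\widetilde h|^2+|\nabla\widetilde h|^2\big)dr\,dx_3\le c\int_\Cy\big(|\nabla h|^2+r^{\frac2p-2}|h|^2\big)dx\le c_p\big(\|h\|_2^2+\|\nabla h\|_2^2\big).$$
The planar Sobolev embedding bounds the $L_p$-norm of $\widetilde h$ over the rectangle. Up to a constant, this norm is the left hand side of \eqref{emb}.

\medskip\noindent
{\bf Step 2.} {\it The swirl vanishes.} Fix $\lambda>0$ and put
$$\Sigma(a)=\esssup_{-a^2<t<0}|\{x\in\Cy(a):\,r|u_\theta(x,t)|>\lambda\}|.$$
This function is non-decreasing, and $\Sigma(a)\le2\pi a^3$. We apply Lemma \ref{flux} to $u^a$ with $\Theta=ru_\theta^a$. Then $V(\lambda)\ge a^{-3}\Sigma(a/2)$, and $|S_\lambda(t)|\le a^{-3}\Sigma(a)$ for a.a. $t$.

Write $u^a=[u^a]+w$ as before. The mean value is parallel to $e_3$, so $|w|$ is axially symmetric and $|u^a_\theta|\le|w|$. In particular, $r|w|>\lambda$ on $S_\lambda(t)$. H\"older's inequality and \eqref{emb} give
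\begin{align*}
\int_{S_\lambda(t)}(1+|u^a|)\,dx&\le\frac1\lambda\int_{S_\lambda(t)}r|w|\,(1+|[u^a]|+|w|)\,dx\\
&\le\frac{c_p}\lambda|S_\lambda(t)|^{1-\frac2p}\|\nabla u^a\|_2\big(1+\|u^a\|_2+\|\nabla u^a\|_2\big).
\end{align*}
Integrate in $t$, use \eqref{small}, and take $p=24/\kappa$. The result is
$$\Sigma(a/2)\le B\,a^{\frac6p-\frac\kappa2}\,\Sigma(a)^{1-\frac2p}=B\,a^{-\frac\kappa4}\,\Sigma(a)^{1-\frac2p},$$
where $B$ does not depend on $a$.

If $\Sigma$ did not vanish identically, it would be bounded below by a positive constant for large $a$. The last inequality would then imply $\Sigma(a)\ge16\Sigma(a/2)$ for all large $a$, which is incompatible with $\Sigma(a)\le2\pi a^3$. Since $\lambda$ is arbitrary, $u_\theta=0$.

\medskip\noindent
{\bf Step 3.} {\it The vorticity vanishes.} Fix $\lambda>0$ again, and define $\Sigma'(a)$ as $\Sigma(a)$ with $r|u_\theta|$ replaced by $|\Gamma|=|\omega_\theta|/r$. Passing from $u$ to $u^a$ multiplies $\Gamma$ by $a^3$ and divides volumes by $a^3$. For large $a$, apply Lemma \ref{cost} to $u^a$ with the single level $\lambda a^3$. By \eqref{small},
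$$\lambda\Sigma'(a/2)\le cMa^{-\kappa}\ln(\lambda a^3)+c(1+M^{\frac12})M^{\frac12}a^{-\frac\kappa2}\to0\qquad\mbox{as }a\to\infty.$$
As $\Sigma'$ is non-decreasing, it vanishes identically. Thus $\curl u=0$, and $\nabla u(\cdot,t)$ is harmonic for a.a. $t$.

For any $x$ and $T>0$, the mean value property and \eqref{liouhyp} yield
$$\int_{-T}^0|\nabla u(x,t)|^2dt\le\frac c{a^3}\int_{Q(a)}|\nabla u|^2dz\le cMa^{-2-\kappa}$$
for all large $a$. Hence $\nabla u=0$, and Theorem \ref{liou} is proved.

\end{document}
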